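\documentclass{siamltex}
\usepackage{amsmath,amssymb}
\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cI{\mathcal{I}}
\def\cK{\mathcal{K}}
\def\cT{\mathcal{T}}
\def\bn{\mathbf{n}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\spec{\operatorname{spec}}

\title{Enhanced propagation of two interacting particles in a chain with dilute impurities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two quantum particles with an on-site interaction, on a one-dimensional lattice with an independent, identically distributed random potential. Shepelyansky predicted in 1994 that the interaction can raise the localization length from its one-particle value $\xi_1$ to order $\xi_1^2$. We prove a lower bound of this order for potentials made of dilute impurities. For every nonzero interaction there is an open interval of impurity strengths such that, at small concentration $\rho$, we have $\xi_1\asymp\rho^{-1}$, while the decay length of the mean two-particle distribution is at least $c\rho^{-2}$. The cause is a resonance: a single impurity, which reflects one particle at every energy, transmits a bound pair totally at a special energy.
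\end{abstract}

\section{Introduction}
A quantum particle on a disordered chain stays within a distance of the order of the localization length $\xi_1$ from its starting point. How an interaction changes this behavior is a basic question in the theory of disordered systems. The simplest model in which it can be asked is that of two particles that interact when they occupy the same site.

Dorokhov \cite{Dor} found that a bound pair with many internal states has a larger localization length than its constituents. Shepelyansky \cite{She} and Imry \cite{Imr} then argued that an on-site interaction of either sign is enough, and that the two-particle localization length $\xi_2$ is of order $\xi_1^2$ when $\xi_1$ is large. This prediction has been disputed ever since. No enhancement was seen in \cite{RS}. According to \cite{PS}, approximate conservation of momentum invalidates the original estimate and leads to an exponent that depends on the interaction. Large simulations reach $\xi_2/\xi_1\approx 15$ without determining the asymptotic law; see \cite{TAEF}, which also reviews the debate. The mathematical literature is about upper bounds, such as localization at strong disorder or weak interaction \cite{AW,CS}. We know of no proof that the ratio $\xi_2/\xi_1$ can be unbounded for this Hamiltonian.

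A different line of work concerns the scattering of a composite particle by one defect. Resonant tunneling of bound pairs is reported for several models in \cite{SK,BK,KLW}. For the on-site interaction and a one-site impurity, Zhang, Braak and Kollar \cite{ZBK} showed that the states that are odd under reflection about the impurity have Bethe form, whereas the even ones do not. It is also known, from the random dimer model, that a chain of individually transparent scatterers supports transport \cite{DWP,JSS}. There the transparency comes from correlations in the potential.

In this paper we prove the quadratic enhancement for Shepelyansky's Hamiltonian, with any interaction strength $U\ne0$ and a potential that is independent from site to site. The disorder is weak in the sense that the impurities have small concentration $\rho$, and their strength lies in an interval with endpoint $U/2$. We show that one impurity is then transparent for a bound pair at a certain energy. A single particle is scattered by every impurity, which gives $\xi_1\asymp\rho^{-1}$. The pair is scattered only where two impurities are close, which gives $\xi_2\ge c\rho^{-2}$. This mechanism is not the one proposed in \cite{She,Imr}, and our result does not cover the potentials of small amplitude used in the simulations.

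The paper has two parts. Section \ref{sec:one} treats a single impurity. The difficulty there is the even wave, which is not explicit and which we control with a Poincar\'e inequality. Section \ref{sec:rand} treats the random chain and contains the main result, Theorem \ref{thm:main}. Section \ref{sec:sum} is a summary, and the proofs are in the two appendices.

\section{Total transmission through one impurity}\label{sec:one}
The model is described in section \ref{sec:setup} and reduced to a one-dimensional equation in section \ref{sec:red}. The odd and even waves are studied in sections \ref{sec:odd} and \ref{sec:even}. They are combined in section \ref{sec:total} into a wave that has no reflected part.

\subsection{Setup}\label{sec:setup}
Let $\Delta f(x)=f(x+1)+f(x-1)$ and let $V$ be a bounded real potential on $\ZZ$. The one-particle Hamiltonian is $h_V=\Delta+V$, and the two-particle Hamiltonian on $\ell^2(\ZZ^2)$ is
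\begin{equation}
H_V=h_V\otimes I+I\otimes h_V+U\,1_{x=y}.
\end{equation}
All two-particle wave functions below are symmetric, $\Psi(x,y)=\Psi(y,x)$, as for two bosons or a spin singlet. We call $\Psi$ even or odd if $\Psi(-x,-y)=\pm\Psi(x,y)$. A function is \emph{decaying} if it is $O(e^{-c|x|})$ on $\ZZ$, or $O(e^{-c(|x|+|y|)})$ on $\ZZ^2$. The letters $C,c$ denote positive constants that may change from line to line.

Conjugation by $(-1)^{x+y}$ turns $H_V$ into minus the Hamiltonian with parameters $(-U,-V)$, so we assume $U>0$. When $V=0$, a bound pair with momentum $k$ has energy
\begin{equation}
E(k)=(U^2+8+8\cos k)^{1/2}.
\end{equation}
In this section $V=w\delta_0$ with $w>0$. The spectrum of $h_V$ then consists of $[-2,2]$ and the simple eigenvalue $b_w=(w^2+4)^{1/2}$. We work near the \emph{threshold point} $(k,w)=(0,w_0)$, where $w_0=U/2$. Define $a\in(0,1)$, $b$ and $\mu$ by
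\begin{equation}
a^{-1}-a=w_0,\qquad b=a^{-1}+a=b_{w_0},\qquad \mu=\frac{b}{w_0}=\frac{1+a^2}{1-a^2}.
\end{equation}
Then $E(0)=2b$. We shall use the two functions
\begin{equation}
\Omega(x,y)=a^{|x-y|},\qquad \chi(x,y)=(|x-y|-\mu)\,a^{|x|+|y|}.
\end{equation}
The first is the bound pair at rest, and satisfies $H_0\Omega=2b\,\Omega$.

\subsection{Reduction to the doubly occupied sites}\label{sec:red}
It is customary to project the two-particle problem on the diagonal $x=y$ \cite{OWM}. We do this by a Schur complement. Let $H_V^>$ be the restriction of $H_V$ to $\ell^2(\{x>y\})$. It is unitarily equivalent to $h_V\otimes I+I\otimes h_V$ on antisymmetric functions. In particular,
\begin{equation}\label{eq:spec}
\spec H^>_{w\delta_0}\subset[-4,\,2+b_w],
\end{equation}
and this interval does not contain $E(k)$ near the threshold point, because $b>2$. The next lemma is proved in Appendix \ref{ap:red}.

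\begin{lemma}\label{lem:red}
Fix $k_0\in[0,\pi)$ with $E(k_0)>4$. Consider a family of uniformly bounded potentials for which $E(k_0)$ is at a uniformly positive distance from $\spec H_V^>$. There is $\kappa>0$ such that the following holds, uniformly in the family, for complex $k$ near $k_0$.

Let $\cB$ be the space with norm $\sup_x e^{-\kappa|x|}|f(x)|$. Each $f\in\cB$ has an extension $\Psi$ to $\ZZ^2$, with $\Psi(x,x)=f(x)$ and
\begin{equation}\label{eq:ext}
|\Psi(x,y)|\le C\sum_n e^{-4\kappa(|x-n|+|y-n|)}|f(n)|,
\end{equation}
which solves $H_V\Psi=E(k)\Psi$ if and only if
\begin{equation}\label{eq:red}
\cA_V(k)f:=(\Delta-2\cos k+Y_V)f=0.
\end{equation}
Every polynomially bounded solution $\Psi$ is obtained in this way. The matrix $Y_V$ is analytic in $k^2$ and $V$, real for real $k$, and covariant under translations and reflections. It satisfies $Y_0=0$ and
\begin{equation}\label{eq:Y}
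|(Y_V-Y_{V'})(x,y)|\le C\sum_n|V(n)-V'(n)|\,e^{-4\kappa(|x-n|+|y-n|)}.
\end{equation}
\end{lemma}

Thus the pair behaves like one particle in a nonlocal potential, which is exponentially concentrated near the impurities.

\subsection{The odd wave}\label{sec:odd}
The odd wave has the Bethe form found in \cite{ZBK}. We verify the formula that we need in Appendix \ref{ap:odd}. Set
\begin{equation}
\sigma=\tfrac12E(k)\tan(k/2),\qquad s=w_0+i\sigma .
\end{equation}

\begin{lemma}\label{lem:odd}
For $k\in(0,\pi)$ and $V=w\delta_0$, the equation $H_V\Psi=E(k)\Psi$ has a bounded real odd solution, with diagonal values
\begin{equation}\label{eq:fo}
f_o(x)=\Im\big[(1-w/s)e^{ikx}\big]+\text{decaying},\qquad x>0.
\end{equation}
At the threshold point there is an odd solution $\Psi_o$ that is positive for $x+y>0$. It is given for $x\ge|y|$ by
\begin{equation}\label{eq:Psio}
\Psi_o=(x+y)\Omega\quad\text{if }y\le0,\qquad \Psi_o=\mu\Omega+\chi\quad\text{if }y\ge0.
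\end{equation}
\end{lemma}

Since $\Psi_o$ is bounded, the odd waves have a resonance at the threshold point. Their phase therefore varies rapidly with $w$ when $k$ is small.

\subsection{The even wave}\label{sec:even}
We need to know that the even waves are not resonant at the same point. Let $\cC$ be the space of real even functions $\beta\Omega+\text{decaying}$, with $\beta\in\RR$. On $\cC$ we have the symmetric bilinear form
\begin{equation}
Q(\Psi,\Psi')=\sum_{\ZZ^2}\Psi\,(2b-H_{w_0\delta_0})\Psi'.
\end{equation}
The following Poincar\'e inequality, proved in Appendix \ref{ap:form}, says that $Q$ has exactly one nonpositive direction.

\begin{lemma}\label{lem:form}
If $\Psi\in\cC\setminus\{0\}$ and $\sum_{x\ge0}a^{2x}\Psi(x,x)=0$, then $Q(\Psi,\Psi)>0$. On the other hand, $Q(\chi,\chi)=-2b<0$.
\end{lemma}

To state its consequence, we introduce the causal inverse of $\Delta-2\cos k$,
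\begin{equation}
\cK g(x)=\sum_{y<x}\frac{\sin k(x-y)}{\sin k}\,g(y).
\end{equation}
The proof of the next lemma is in Appendix \ref{ap:even}.

\begin{lemma}\label{lem:even}
Let $V=w\delta_0$, with $(k,w)$ near the threshold point. Then $I+\cK Y_V$ is invertible on $\cB$, and equation \eqref{eq:red} has an even solution
\begin{equation}\label{eq:fe}
f_e(x)=\frac{\sin k|x|}{k}-X\cos kx+\text{decaying}.
\end{equation}
The coefficient $X$ is a real analytic function of $(k^2,w)$, and $X(0,w_0)<\mu/2$.
\end{lemma}

\subsection{Total transmission}\label{sec:total}
There is no reflection when the phases of the even and odd waves differ by $\pi/2$. The next theorem, proved in Appendix \ref{ap:total}, shows that this occurs.

\begin{theorem}\label{thm:total}
For every $U>0$ there is $\delta>0$ with the following property. If $U/2<w<U/2+\delta$, there are $k_*\in(0,\pi)$ and $\cT\in\mathbb C$, with $|\cT|=1$, such that $\cA_{w\delta_0}(k_*)F=0$ has a solution
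\begin{equation}
F(x)=\begin{cases}e^{ik_*x}+\text{decaying},&x\le0,\\ \cT e^{ik_*x}+\text{decaying},&x>0.\end{cases}
\end{equation}
Moreover, $I+\cK Y_{w\delta_0}$ is invertible at $k_*$, and the energy $E_*=E(k_*)$ satisfies
\begin{equation}\label{eq:gap}
2+b_w<E_*<2b_w .
\end{equation}
\end{theorem}

The first inequality in \eqref{eq:gap} prevents an impurity from breaking the pair. The second keeps the pair off resonance with the states in which the particles are trapped by two different impurities.

\section{Enhanced propagation in the random chain}\label{sec:rand}
We define the random model in section \ref{sec:rsetup} and determine its localization length without interaction in section \ref{sec:free}. In section \ref{sec:sparse} we construct pair waves in a sparse array of impurities. They lead to the enhancement stated in section \ref{sec:main}.

\subsection{Setup}\label{sec:rsetup}
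Fix $U>0$ and $w$ as in Theorem \ref{thm:total}. From now on, constants depend only on $U$ and $w$, and $\rho$ is sufficiently small. The potential is
\begin{equation}
V(x)=w\,\omega_x+\zeta_x,\qquad \PP(\omega_x=1)=\rho=1-\PP(\omega_x=0),\qquad|\zeta_x|\le\rho^2,
\end{equation}
where $(\omega_x)$ and $(\zeta_x)$ are two independent i.i.d.\ sequences. The choice $\zeta=0$ gives the Bernoulli model. The term $\zeta$ is included to allow potentials that have a density.

The initial state is a pair on the first $\ell$ sites,
\begin{equation}
\phi_\ell=\ell^{-1/2}\sum_{x=0}^{\ell-1}e^{-ik_*x}\delta_{(x,x)},\qquad1\le\ell\le1/\rho .
\end{equation}
For $\ell=1$ both particles start at the origin. For an integer $R\ge 1$, the probability of finding them both beyond distance $R$, on the same side, is
\begin{equation}
P_\ell(R,t)=\|1_{\Lambda_R}e^{-itH_V}\phi_\ell\|^2,\qquad\Lambda_R=\{x,y\ge R\}\cup\{x,y\le-R\}.
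\end{equation}
Let $\gamma(E)$ be the Lyapunov exponent of $h_V$. We define the localization lengths by
\begin{equation}\label{eq:xi}
\frac1{\xi_1}=\inf_{E\in\RR}\gamma(E),\qquad
\frac1{\xi_2}=\limsup_{R\to\infty}\Big[-\frac1R\log\sup_{t\ge0}\EE P_1(R,t)\Big].
\end{equation}
Note that $\xi_1$ is the largest one-particle localization length over all energies.

\subsection{Localization without interaction}\label{sec:free}
The reference for the enhancement is given by the next proposition, proved in Appendix \ref{ap:free}.

\begin{proposition}\label{prop:free}
We have $c/\rho\le\xi_1\le C/\rho$. If $\zeta_x$ is uniform on $[-\rho^2,\rho^2]$, then
\begin{equation}\label{eq:dl}
\EE\sup_t|\langle\delta_x,e^{-ith_V}\delta_0\rangle|\le C\rho^{-2}e^{-c\rho|x|}.
\end{equation}
In that case, if the interaction is switched off, $\EE\sup_tP_\ell(R,t)\le C\rho^{-3}e^{-c\rho R}$, so that $\xi_2\le C\xi_1$.
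\end{proposition}

\subsection{Pair waves in a sparse array}\label{sec:sparse}
The next lemma is deterministic. It says that a pair wave with momentum near $k_*$ grows by only a factor $1+O(\rho)$ at an isolated impurity. Two impurities at distance $d$ contribute a further factor $1+O(e^{-cd})$. The proof is in Appendix \ref{ap:sparse}.

\begin{lemma}\label{lem:sparse}
There are positive constants $C,c,\kappa,D$ such that the following holds for small $\rho$, for $1\le\ell\le1/\rho$ and for complex $k$ with $|k-k_*|\le\rho/4$. Let $\cI\subset\ZZ$ be a finite nonempty set whose points are at distance at least $D$ from each other and from $[0,\ell]$. Let $V=w1_\cI+\zeta$, with $\|\zeta\|_\infty\le\rho^2$, and put
\begin{equation}
S(\cI)=\rho\,\#\cI+\sum_{n\ne n'\in\cI}e^{-c|n-n'|}.
\end{equation}
Then $H_V\Psi=E(k)\Psi$ has a solution that satisfies
\begin{align}
|\Psi(x,x)-e^{ik_*x}|&\le1/2,\qquad 0\le x<\ell,\label{eq:near}\\
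|\Psi(x,y)|&\le Ce^{-2\kappa|x-y|}\min\Big\{e^{\kappa|x|/5},\;e^{(|\Im k|+C\rho^2)|x|+CS(\cI)}\Big\}.\label{eq:growth}
\end{align}
\end{lemma}

\subsection{Enhancement of the localization length}\label{sec:main}
We observe the pair at distance $R$ over times of order $R$, by means of the average
\begin{equation}
\overline P_\ell(R)=\frac2R\int_0^\infty e^{-2t/R}P_\ell(R,t)\,dt .
\end{equation}
Our main result is the following theorem, proved in Appendix \ref{ap:main}.

\begin{theorem}\label{thm:main}
Let $U>0$ and $U/2<w<U/2+\delta$, with $\delta$ as in Theorem \ref{thm:total}. For all sufficiently small $\rho$, all $1\le\ell\le1/\rho$ and all $R\ge C/\rho$,
\begin{equation}\label{eq:main}
\EE\overline P_\ell(R)\ge c\,\rho\ell\;e^{-C\rho^2R}
\end{equation}
and
\begin{equation}\label{eq:prob}
\PP\big(\overline P_\ell(R)\ge c\,\rho\ell\big)\ge1-C(\rho\ell+\rho^2R).
\end{equation}
In particular,
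\begin{equation}
\xi_2\ge c\rho^{-2}\ge c'\xi_1^2 .
\end{equation}
The same holds for $U<0$, with the signs of $w$ and $k_*$ reversed.
\end{theorem}

Two choices of the initial state show that the enhancement is not confined to the tails of the distribution.

$\bullet$ Take $\ell\approx\varepsilon/\rho$ and $R\approx\varepsilon/\rho^2$, with $\varepsilon$ small and fixed. The pair starts within one localization length. By \eqref{eq:prob}, for all but a fraction $C\varepsilon$ of the potentials, a part $c\varepsilon$ of the wave packet travels a distance of order $\xi_1^2$, in a time of the same order. This part does not tend to zero with $\rho$.

$\bullet$ Take $\ell=1$ and $R\approx\rho^{-2}$. Then \eqref{eq:main} gives
\begin{equation}
\sup_t\,\EE\sum_{x,y}(x^2+y^2)\,\big|e^{-itH_V}\delta_{(0,0)}(x,y)\big|^2\ge c\,\xi_1^3 .
\end{equation}
For uniform $\zeta_x$ and no interaction, \eqref{eq:dl} bounds the same quantity from above by $C\xi_1^2\log^2\xi_1$.

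\section{Summary}\label{sec:sum}
We have proved that an on-site interaction of any nonzero strength can increase the localization length of two particles in an i.i.d.\ potential to at least the order $\xi_1^2$ predicted by Shepelyansky. The proof uses the reflection symmetry of a single impurity, an explicit odd wave and an inequality for the even one. These give an energy at which the impurity is transparent for the pair.

The result has three limitations. It concerns dilute impurities with strength in an interval that depends on $U$, so the original question for uniformly distributed potentials of small amplitude remains open. The length $\xi_2$ in \eqref{eq:xi} describes the mean distribution, and our statement for typical potentials covers distances up to order $\xi_1^2$. We do not estimate the almost sure decay rate of the Green's function at infinity. Finally, we give no upper bound on $\xi_2$.

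\appendix
\section{Derivation of the results for one impurity}
We use two standard facts. The first is the Combes--Thomas estimate \cite{CT}, \cite[Chapter 10]{AWbook}. For a discrete Schr\"odinger operator on a subset of $\ZZ^2$, and $z$ at distance at least $g>0$ from its spectrum, the resolvent kernel is bounded by $Ce^{-c|\bn-\bn'|}$, with constants that depend only on $g$.

The second is the ground state representation. Let $\mathsf H$ be such an operator, with bounded potential, and let $\Phi>0$ solve $\mathsf H\Phi=E\Phi$. The ratios of neighboring values of $\Phi$ are then bounded. Summation by parts gives, for real $\Psi\in\ell^2$,
\begin{equation}\label{eq:gsr}
\langle\Psi,(E-\mathsf H)\Psi\rangle=\sum_{\text{edges }\{\bn,\bn'\}}\Phi(\bn)\Phi(\bn')\Big[\frac{\Psi(\bn)}{\Phi(\bn)}-\frac{\Psi(\bn')}{\Phi(\bn')}\Big]^2 .
\end{equation}

\subsection{Proof of Lemma \ref{lem:red}}\label{ap:red}
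Write $E=E(k)$ and $G_V=(E-H_V^>)^{-1}$. Define $(Bf)(x+1,x)=f(x)+f(x+1)$, and let $Bf$ vanish at the other points of $\{x>y\}$. For a symmetric $\Psi$ with diagonal $f$, the equation off the diagonal is $(E-H_V^>)\Psi=Bf$. We define the extension by $\Psi=G_VBf$. The Combes--Thomas estimate gives \eqref{eq:ext}. It also shows that this is the only polynomially bounded solution off the diagonal when $f$ is polynomially bounded. The equation on the diagonal becomes $L_Vf=0$, where
\[
L_V=E-U-2V-2B^TG_VB .
\]

For $V=0$, the extension of $e^{ipx}$ is $e^{ip(x+y)/2}r^{|x-y|}$, where $|r|<1$ and $2\cos(p/2)(r+r^{-1})=E$. Hence $L_0$ is the convolution with symbol $\sqrt{E^2-8-8\cos p}-U$. Let $C_k$ be the convolution with symbol
\[
\tfrac14\big(\sqrt{E^2-8-8\cos p}+U\big).
\]
This symbol is analytic and nonzero in a strip around the real axis, so $C_k$ and its inverse have exponentially decaying kernels. Multiplying the symbols, we get $C_kL_0=2\cos k-\Delta$. Therefore $-C_kL_V=\cA_V(k)$, with $Y_V=C_k(L_0-L_V)$.

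With $W=V-V'$, the resolvent identity gives
\[
L_{V'}-L_V=2W+2B^TG_V\,[W(x)+W(y)]\,G_{V'}B .
\]
We apply the Combes--Thomas estimate to both resolvents and sum over the coordinate on which $W$ does not act. This gives \eqref{eq:Y}, for $\kappa$ small enough. The remaining properties of $Y_V$ follow from its formula. $\Box$

\subsection{Proof of Lemma \ref{lem:odd}}\label{ap:odd}
Let $r\in(0,1)$ solve $2\cos(k/2)(r^{-1}-r)=U$, and put $z=re^{ik/2}$. Then
\[
z+z^{-1}+\bar z+\bar z^{-1}=E(k),\qquad \bar z^{-1}-\bar z=s .
\]
For $x\ge|y|$ define
\[
\Psi=\Im[z^xg(y)],\qquad g(y)=\begin{cases}\bar z^{-y},&y\le0,\\(1-w/s)\bar z^{-y}+(w/s)\bar z^{\,y},&y\ge0.\end{cases}
\]
This vanishes for $y=-x$, so it extends to a symmetric odd function on $\ZZ^2$. By symmetry, the equation holds on $x+y=0$. Since $h_{w\delta_0}g=(\bar z+\bar z^{-1})g$, it also holds for $x>|y|$.

It remains to check the points $x=y\ge1$, where the equation is
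\[
2\Psi(x+1,x)+2\Psi(x,x-1)+(U-E)\Psi(x,x)=0 .
\]
For $z^xq^y$ with $q=\bar z^{\pm1}$, the left side equals $(U-\bar s-q+q^{-1})(zq)^x$. This is $0$ for $q=\bar z^{-1}$ and $2s|z|^{2x}$ for $q=\bar z$. The total is $\Im[2w|z|^{2x}]=0$. Setting $y=x$ in $\Psi$ gives \eqref{eq:fo}.

For $w=w_0$ and $k\to0$ we have $r=a+O(k^2)$ and $\sigma=bk/2+O(k^3)$. Thus $2\Psi/k$ converges pointwise to \eqref{eq:Psio}. Positivity follows by writing $\mu\Omega+\chi=\mu(a^{x-y}-a^{x+y})+(x-y)a^{x+y}$ for $0\le y\le x$. $\Box$

\subsection{Proof of Lemma \ref{lem:form}}\label{ap:form}
Put $u=\Psi/\Omega$ and $g_x=u(x,0)$. For sequences on $x\ge0$ write $\|g\|^2=\sum_{x\ge0}a^{2x}g_x^2$. Let $\cD(u)$ be the sum of $\Omega(\bn)\Omega(\bn')[u(\bn)-u(\bn')]^2$ over the edges of the wedge $\mathcal W=\{0\le y\le x\}$. Let $\cD'(u)$ be the same sum over the edges with an endpoint in $\{xy<0\}$. We apply \eqref{eq:gsr} to $H_0$, $\Phi=\Omega$ and the decaying part of $\Psi$. Using the symmetries of $\Psi$, we obtain
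\begin{equation}\label{eq:Qsplit}
Q(\Psi,\Psi)=4\big[\cD(u)-w_0\|g\|^2\big]+\cD'(u)+2w_0g_0^2 .
\end{equation}
We show that the bracket is nonnegative.

Let $\mathsf Su(x,y)=u(x+1,y+1)$ on $\mathcal W$. The function $u$ is bounded along each line parallel to the diagonal, and $\cD(\mathsf Su)\le\cD(u)$. Hence $v=\sum_{j\ge0}a^{2j}\mathsf S^ju$ is well defined, $\cD(v)<\infty$ and $u=v-a^2\mathsf Sv$. Expanding the quadratic form gives
\begin{equation}\label{eq:allpass}
\cD(u)=\cD(a^2v-\mathsf Sv)+(1-a^4)\big[\cD(v)-\cD(\mathsf Sv)\big].
\end{equation}
The last difference involves only the edges of $\mathcal W$ that touch the axis $y=0$. With
\[
p_x=v(x,0),\qquad d_x=p_{x+1}-p_x,\qquad q_x=v(x+1,1)-v(x+1,0),
\]
it equals $a(\|d\|^2+\|q\|^2)$.

We have $g_x=g'_x-a^2q_x$, where $g'_x=p_x-a^2p_{x+1}$. The hypothesis on $\Psi$ says that $p_0=0$. Also, $a^xp_x=\sum_ja^{2j}\Psi(x+j,j)\to0$ as $x\to\infty$. Multiplying the identity
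\[
(g'_x)^2-a^2d_x^2=(1-a^2)(p_x^2-a^2p_{x+1}^2)
\]
by $a^{2x}$ and summing, we find $\|g'\|=a\|d\|$. Since $w_0=(1-a^2)/a$, it follows that
\begin{equation}\label{eq:chain}
w_0\|g\|^2\le w_0\big(a\|d\|+a^2\|q\|\big)^2\le(1-a^4)\,a\,(\|d\|^2+\|q\|^2)\le\cD(u).
\end{equation}
Thus $Q(\Psi,\Psi)\ge0$.

Suppose that $Q(\Psi,\Psi)=0$. By \eqref{eq:Qsplit}, $g_0=0$ and $\cD'(u)=0$, so $g_x=g_1$ for $x\ge1$. There is also equality throughout \eqref{eq:chain}. From $g_0=p_0=0$ we get $v(1,1)=0$. The first entries of $g'$ and $-a^2q$ are therefore $-a^2p_1$ and $a^2p_1$, and equality in the triangle inequality forces $p_1=0$.

By \eqref{eq:allpass}, the function $a^2v-\mathsf Sv$ is constant on $\mathcal W$, and it vanishes at the origin. Hence $u=(1-a^4)v$ and $g_1=0$. Then $g=0$ and $\cD(u)=\cD'(u)=0$, so $\Psi=0$. This proves the first statement.

For the second, note that $\Phi=a^{|x|+|y|}$ is an eigenfunction with eigenvalue $2b$ of the operator with potential $w_0\delta_0$ and no interaction. The ratio $\chi/\Phi$ changes by $\pm1$ along each edge. By \eqref{eq:gsr},
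\[
Q(\chi,\chi)=\sum_{\text{edges}}\Phi(\bn)\Phi(\bn')-U\mu^2\sum_xa^{4|x|}
=\frac{4\mu}{w_0}-\frac{2\mu(w_0^2+2)}{w_0}=-2b .\qquad\Box
\]

\subsection{Proof of Lemma \ref{lem:even}}\label{ap:even}
Lemma \ref{lem:form} implies that $Q$ cannot be nonpositive on a two-dimensional subspace of $\cC$. Consequently,
\begin{equation}\label{eq:index}
\Psi\in\cC\setminus\{0\}\ \text{ and }\ Q(\Psi,\chi)=0\quad\Longrightarrow\quad Q(\Psi,\Psi)>0 .
\end{equation}
In particular, $\cC$ contains no nonzero solution at the threshold point.

Write $Y=Y_{w\delta_0}$. By \eqref{eq:Y}, it maps $\cB$ into functions that are $O(e^{-4\kappa|x|})$. For such a function $g$ and small $k$, $\cK g$ decays at $-\infty$. At $+\infty$ it is a free wave, meaning a solution of $\Delta f^0=2\cos k\,f^0$, plus a decaying term. Hence $\cK Y$ is compact on $\cB$ and analytic in $(k^2,w)$. The solutions of \eqref{eq:red} in $\cB$ are the solutions of
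\begin{equation}\label{eq:LS}
(I+\cK Y)f=f^0,
\end{equation}
with $f^0$ a free wave.

\emph{Asymptotics at the threshold point.} Here any solution is $\alpha_\pm x+\beta_\pm+\text{decaying}$ as $x\to\pm\infty$. Its extension is
\[
\Psi=\big[\alpha_\pm(x+y)/2+\beta_\pm\big]\Omega+\text{decaying},\qquad\pm(x+y)\ge0 .
\]
Indeed, the explicit term solves the equation and has the correct diagonal values up to decaying errors, and $G_V$ preserves decay.

Consider the sum of $\Psi(\bn')\Psi_o(\bn)-\Psi(\bn)\Psi_o(\bn')$ over the edges that join $\bn$ on the line $x+y=m$ to $\bn'$ on the line $x+y=m+1$. By Green's identity, it does not depend on $m$. Since $\Psi_o=\pm\mu\Omega+\text{decaying}$ on the two half planes, its limits as $m\to\pm\infty$ are $\pm\frac\mu2\alpha_\pm\sum_{j\in\ZZ}a^{|j|+|j+1|}$. Therefore
\begin{equation}\label{eq:flux}
\alpha_+=-\alpha_- .
\end{equation}

\emph{Invertibility.} Let $f$ be a real solution of \eqref{eq:LS} at the threshold point, with $f^0=0$. Then $\alpha_-=\beta_-=0$, and $\alpha_+=0$ by \eqref{eq:flux}. The even part of $\Psi$ is a solution in $\cC$, so it vanishes. Thus $\Psi$ is odd and decaying, and it vanishes on $x+y=0$. Formula \eqref{eq:gsr} on the half plane $x+y>0$, with $\Phi=\Psi_o$, shows that $\Psi$ is a multiple of $\Psi_o$. Since $\Psi_o$ does not decay, $\Psi=0$. By the Fredholm alternative, $I+\cK Y$ is invertible at the threshold point, and hence nearby.

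Now solve \eqref{eq:LS} with $f^0=\sin(kx)/k$. Up to a decaying term, $f(x)+f(-x)$ is a combination of $\sin(k|x|)/k$ and $\cos kx$, with real analytic coefficients. At the threshold point the first coefficient is $\alpha_+-\alpha_-=-2$. Dividing by this coefficient gives \eqref{eq:fe}.

\emph{The bound on $X$.} We work at the threshold point and write $H=H_{w_0\delta_0}$. Define
\[
\Psi_D=|x+y|\Omega-|\Psi_o|=(|x+y|-\mu)\Omega+\text{decaying}.
\]
By \eqref{eq:Psio}, $\Psi_D$ vanishes for $xy\le0$, and $\Psi_D(x,1)=w_0xa^x$ for $x\ge1$. It solves the equation for $xy>0$, because $H_0[(x+y)\Omega]=2b(x+y)\Omega$. Hence $J=(H-2b)\Psi_D$ is supported on the axes, with
\[
J(x,0)=J(0,x)=w_0|x|a^{|x|}.
\]

Let $\Psi_e$ be the extension of $f_e$, and put $\Theta=2\Psi_e-\Psi_D$. Then $\Theta=\beta\Omega+\text{decaying}$, with $\beta=\mu-2X$. Thus $\Theta\in\cC$, and $(2b-H)\Theta=J\ne0$. We have
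\[
Q(\chi,\Theta)=4w_0\sum_{x\ge1}x(x-\mu)a^{2x}=0,
\]
so \eqref{eq:index} gives $0<Q(\Theta,\Theta)=\sum J\Theta$. The function $\Theta-\beta\Omega$ is decaying, and $(H-2b)(\Theta-\beta\Omega)$ is supported on the axes, where $\Psi_D=0$. Therefore
\[
\sum J(\Theta-\beta\Omega)=\sum\Psi_D\,(H-2b)(\Theta-\beta\Omega)=0 .
\]
We conclude that $\beta\sum J\Omega>0$, which means that $X<\mu/2$. $\Box$

\subsection{Proof of Theorem \ref{thm:total}}\label{ap:total}
Consider the equation
\begin{equation}\label{eq:match}
w\,(w_0+k\sigma X)-w_0^2-\sigma^2=0 .
\end{equation}
Its left side is analytic in $(k^2,w)$ and vanishes at the threshold point. There, its derivative in $w$ is $w_0>0$, and its derivative in $k^2$ is $\frac12bw_0(X-\mu/2)<0$. By the implicit function theorem, \eqref{eq:match} has a small root $k_*>0$ for every $w$ slightly larger than $w_0$.

At this root,
\[
1-\frac ws=\frac{w\sigma}{|s|^2}\,\beta,\qquad\beta=k_*X+i,
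\]
while $-k_*f_e=\Re[\beta e^{ik_*|x|}]+\text{decaying}$. In view of \eqref{eq:fo}, the function
\[
F=\frac1{\bar\beta}\Big(-k_*f_e+i\frac{|s|^2}{w\sigma}f_o\Big)
\]
has the stated form, with $\cT=\beta/\bar\beta$. The invertibility is part of Lemma \ref{lem:even}. Finally, $E_*<2b<2b_w$, and $E_*>2+b_w$ for small $\delta$, because $b>2$. $\Box$

\section{Derivation of the results for the random chain}

\subsection{Proof of Proposition \ref{prop:free}}\label{ap:free}
We estimate the averaged action of the transfer matrices on $L^2(\RR)$, in the manner of \cite{KS,SVW}. Define the unitary operator $\mathcal Jf(x)=|x|^{-1}f(1/x)$ and the contraction
\[
T_Ef(x)=\EE\big[(\mathcal Jf)(E-V(0)-x)\big].
\]
We claim that
\begin{equation}\label{eq:T2}
\sup_E\|T_E^2\|\le1-c\rho .
\end{equation}

Let $\tau$ be the translation by $w$, let $\mathcal M=1-\rho+\rho\tau$, and put $d(f)=\|f-\tau f\|$. Translations commute with $\mathcal M$, and reflections conjugate it to $\mathcal M^*$. Conditioning on the variables $\zeta$ thus gives $\|T_E^2\|\le\|\mathcal M^*\mathcal J\mathcal M\|$. Since $\|\mathcal Mf\|^2=\|\mathcal M^*f\|^2=\|f\|^2-\rho(1-\rho)d(f)^2$, we have
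\[
\|\mathcal M^*\mathcal J\mathcal Mf\|^2=\|f\|^2-\rho(1-\rho)\big[d(f)^2+d(\mathcal J\mathcal Mf)^2\big].
\]
Moreover, $d(\mathcal Jf)\le d(\mathcal J\mathcal Mf)+2\rho\,d(f)$. So it suffices to prove $d(f)+d(\mathcal Jf)\ge c\|f\|$.

Choose an integer $q\ge2/w$. On one of the four disjoint intervals $(-1,1)+jqw$, $0\le j\le3$, the norm of $f$ is at most $\|f\|/2$. Hence
\[
\|f\|_{L^2(-1,1)}\le\tfrac12\|f\|+3q\,d(f).
\]
The same inequality for $\mathcal Jf$ bounds the norm of $f$ on $|x|>1$. Together they give $\|f\|\le\|f\|/\sqrt2+3q[d(f)+d(\mathcal Jf)]$, which proves \eqref{eq:T2}.

Let $M_n$ be the $n$-step transfer matrix at energy $E$, and let $f_0(x)=(1+x^2)^{-1/2}$. Then
\[
T_E^nf_0(x)=\EE\|M_n(1,x)^T\|^{-1}\ge f_0(x)\,\EE\|M_n\|^{-1}.
\]
By \eqref{eq:T2} and Jensen's inequality, $\gamma(E)\ge c\rho$ for all $E$. At $E=0$ the one-step matrix has norm at most $1+|V|$, so $\gamma(0)\le\EE|V(0)|\le C\rho$.

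Suppose now that $V(0)$ has a bounded density $\nu$ supported in $[-v,v]$. The Kunz--Souillard bound \cite{KS}, \cite[Section 9.5]{CFKS} states that, for $x\ne0$,
\[
\EE\sup_t|\langle\delta_x,e^{-ith_V}\delta_0\rangle|\le\|\nu\|_\infty\int_{-2-v}^{2+v}\|T_E^{|x|-1}\|\,dE .
\]
For uniform $\zeta_x$ we have $\|\nu\|_\infty\le\rho^{-2}$, and \eqref{eq:dl} follows. Without interaction, the first particle evolves under $h_V$ from the uniform mixture of $\delta_0,\dots,\delta_{\ell-1}$. Summing \eqref{eq:dl} gives the bound on $P_\ell$. $\Box$

\subsection{Proof of Lemma \ref{lem:sparse}}\label{ap:sparse}
In this proof $o(1)$ denotes a quantity that tends to zero as $D\to\infty$ and $\rho\to0$, uniformly in all other data. Until the last step, the constants do not depend on $D$.

Take a partition of unity $\sum_j\theta_j^2=1$, by functions with supports shorter than $D$ and Lipschitz constants $C/D$. Each support contains at most one impurity, and $\sum_j\|[h_V,\theta_j]f\|^2\le CD^{-2}\|f\|^2$. Hence $\spec h_V$ lies within $C/D+\rho^2$ of $[-2,2]\cup\{b_w\}$. By \eqref{eq:gap}, $E_*$ is then at a uniformly positive distance from $\spec H_V^>$, and Lemma \ref{lem:red} applies with $k_0=k_*$. We write $\cA=\cA_V(k)$ and $\cA_*=\cA_{w\delta_0}(k_*)$. We also put $F_+=F$ and $F_-=\bar F$, so that
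\[
F_\pm(x)=e^{\pm ik_*x}\,\cT^{\pm1_{x>0}}+r_\pm(x),\qquad r_\pm\text{ decaying}.
\]

\emph{Step 1: Fundamental solutions for one impurity.} We claim that for each $j\in\ZZ$ there are numbers $|\alpha_j^\pm|\le C$ and a function $|\lambda_j(x)|\le Ce^{-c|x-j|}$ such that
\begin{equation}\label{eq:fund}
\cA_*\Big[1_{x>j}\sum_\pm\alpha_j^\pm F_\pm+\lambda_j\Big]=\delta_j .
\end{equation}
Let $Z_j$ be the combination of $F_\pm$ that is asymptotic to $\sin k_*(x-j)/\sin k_*$, at $+\infty$ if $j\ge0$ and at $-\infty$ if $j<0$. Its coefficients are bounded. By \eqref{eq:Y}, the error $e_j=\delta_j-\cA_*(1_{x>j}Z_j)$ is $O(e^{-c(|x|+|j|)})$. For $j<0$ this is seen by writing $\cA_*(1_{x>j}Z_j)=-\cA_*(1_{x\le j}Z_j)$.

With $Y=Y_{w\delta_0}$, put $g=(I+\cK Y)^{-1}\cK e_j$. Then $\cA_*g=e_j$ and $g=\cK(e_j-Yg)$, where $e_j-Yg=O(e^{-c(|x|+|j|)})$. Hence
\[
g=1_{x>0}Z_j'+O(e^{-c(|x|+|j|)}),
\]
where $Z'_j$ is a combination of $F_\pm$ with coefficients $O(e^{-c|j|})$. Since $(1_{x>0}-1_{x>j})Z_j'=O(e^{-c|x-j|})$, the function $1_{x>j}Z_j+g$ has the form required in \eqref{eq:fund}.

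\emph{Step 2: Approximate waves.} Define $N(0)=0$ and $N(x+1)-N(x)=1_\cI(x)$, and let
\[
\Phi_\pm(x)=e^{\pm ikx}\cT^{\pm N(x)}+\sum_{n\in\cI}e^{\pm ikn}\cT^{\pm N(n)}r_\pm(x-n).
\]
Let $d_1(x)\le d_2(x)$ be the distances from $x$ to the two nearest impurities, with $d_2=\infty$ if there is only one. For a suitable $c_1>0$ put
\[
\epsilon(x)=\rho^2+\rho\,e^{-c_1d_1(x)}+e^{-c_1d_2(x)} .
\]
Since $d_2\ge D/2$, we have $\sup\epsilon=o(1)$. We claim that
\begin{equation}\label{eq:approx}
|\Phi_\pm(x)|\le C|e^{\pm ikx}|,\qquad|\cA\Phi_\pm(x)|\le C\epsilon(x)|e^{\pm ikx}| .
\end{equation}

The first bound holds because $|\cT|=1$. For the second, fix $x$ and a nearest impurity $n$. By \eqref{eq:Y}, replacing $V$ by $w\delta_n$ changes $\cA\Phi_\pm(x)$ by at most $C(\rho^2+e^{-cd_2(x)})|e^{\pm ikx}|$. An error of the same size results from replacing $\Phi_\pm$ by
\[
e^{\pm ikn}\cT^{\pm N(n)}F_{\pm,k}(\cdot-n),\qquad F_{\pm,k}(x)=e^{\pm ikx}\cT^{\pm1_{x>0}}+r_\pm(x).
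\]
This is because the two functions differ only by terms due to the other impurities, and the kernel of $\cA$ decays exponentially. Finally, $\cA_{w\delta_0}(k)F_{\pm,k}$ is uniformly decaying and analytic in $k$, and it vanishes at $k_*$. It is thus $O(\rho e^{-c|x|})$. This proves \eqref{eq:approx}.

\emph{Step 3: An approximate inverse.} For $y\in\ZZ$, let $n$ be a nearest impurity and put $j=y-n$. Let $\vartheta_y=1_{x>y}$ if $y\ge0$, and $\vartheta_y=1_{x>y}-1$ if $y<0$. Define
\[
\Xi_y=\sum_\pm\alpha_j^\pm e^{\pm ik_*j}e^{\mp iky}\cT^{\mp N(n)}\Phi_\pm,\qquad
\Gamma_y=\vartheta_y\Xi_y+\lambda_j(\cdot-n).
\]
By \eqref{eq:approx}, $|\Xi_y(x)|\le Ce^{|\Im k||x-y|}$, and $\cA\Xi_y(x)$ obeys this bound with an extra factor $\epsilon(x)$. We have
\[
\cA\Gamma_y=\vartheta_y\cA\Xi_y+\big\{[\cA,1_{x>y}]\,\Xi_y+\cA\lambda_j(\cdot-n)\big\}.
\]
The term in braces is $O(e^{-c|x-y|})$. By \eqref{eq:fund}, it would equal $\delta_y$ if $\cA$ and $\Xi_y$ were replaced by the translates by $n$ of $\cA_*$ and $\sum_\pm\alpha_j^\pm F_\pm$. On any fixed neighborhood of $y$, these replacements change the kernel and the function by $o(1)$. After decreasing $c$, we obtain $\cA\Gamma_y=\delta_y+\mathcal R(\cdot,y)$, with
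\begin{equation}\label{eq:R}
|\mathcal R(x,y)|\le o(1)\,e^{-c|x-y|}+C|\vartheta_y(x)|\,\epsilon(x)\,e^{|\Im k||x-y|}.
\end{equation}

\emph{Step 4: The exact wave.} Let $\Sigma(x)$ be the sum of $\epsilon$ over the sites between $0$ and $x$, endpoints included. For a constant $A\ge1$, define the weight and the norm
\[
m(x)=e^{|\Im k||x|+A\Sigma(x)},\qquad\|g\|_m=\sum_x|g(x)|/m(x).
\]
For fixed $A$, the Lipschitz constant of $\log m$ is $o(1)$. On the support of $\vartheta_y$ we have $|x-y|=|x|-|y|$. Comparison with $\int_0^\infty e^{-As}ds$ gives
\[
\sum_x|\vartheta_y(x)|\,\epsilon(x)\,e^{-A[\Sigma(x)-\Sigma(y)]}\le A^{-1}+\sup\epsilon .
\]
By \eqref{eq:R}, the operator norm of $\mathcal R$ for $\|\cdot\|_m$ is at most $C/A+o(1)$. In the same way, $\|\cA\Phi_+\|_m\le C/A$.

We choose $A$ large, then $D$ large and $\rho$ small. The equation $(I+\mathcal R)g=-\cA\Phi_+$ then has a solution with $\|g\|_m\le C/A$. Since $|\Gamma_y(x)|\le Cm(x)/m(y)$, the series
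\[
f=\Phi_++\sum_yg(y)\Gamma_y
\]
converges absolutely. It satisfies $\cA f=0$ and $|f-\Phi_+|\le Cm/A$. Let $\Psi$ be the extension of $f$.

For $0\le x<\ell$ we have $\Sigma(x)\le\rho+Ce^{-cD}$, so $m(x)\le2$. Also, $\Phi_+(x)=e^{ikx}+O(e^{-cD})$ and $|e^{ikx}-e^{ik_*x}|\le e^{1/4}-1<0.3$. This gives \eqref{eq:near}.

By \eqref{eq:ext}, $|\Psi(x,y)|\le Ce^{-2\kappa|x-y|}m(x)$. The small Lipschitz constant of $\log m$ gives $m(x)\le2e^{\kappa|x|/5}$. If $n,n'$ are the two impurities nearest to $x$, then $d_2(x)\ge\frac12|x-n|+\frac14|n-n'|$. Summing over the sites, we get $\Sigma(x)\le\rho^2(|x|+1)+CS(\cI)$, with $c=c_1/4$ in the definition of $S$. This proves \eqref{eq:growth}. $\Box$

\subsection{Proof of Theorem \ref{thm:main}}\label{ap:main}
We pass from slowly growing solutions to transport by Parseval's identity, as in \cite{DT,JSS}.

Let $\cI_R=\{|x|\le5R:\omega_x=1\}$ and $S_R=S(\cI_R)$. Let $\mathcal G$ be the event that the points of $\cI_R$ are at distance at least $D$ from each other and from $[0,\ell]$. On $\mathcal G$ we apply Lemma \ref{lem:sparse} to $\cI=\cI_R\cup\{6R\}$. The extra point makes the set nonempty and changes $S$ by at most $C$. The corresponding potential agrees with the random one on $[-5R,5R]$.

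Let $z=E+i/R$, where $|E-E_*|\le c_0\rho$ and $R\ge1/(c_0\rho)$. Since $E'(k_*)\neq0$, for small $c_0$ we can write $z=E(k)$ with $|k-k_*|\le\rho/4$ and $|\Im k|\le C/R$. For $|x|\le5R$, the solution given by the lemma satisfies
\[
|\Psi(x,y)|\le e^{-2\kappa|x-y|}\min\{Ce^{\kappa R},M\},\qquad M=Ce^{C(\rho^2R+S_R)} .
\]

Let $\theta$ be a symmetric cutoff with Lipschitz constant $1/R$, equal to $1$ for $\max(|x|,|y|)\le3R$ and to $0$ for $\max(|x|,|y|)\ge4R$. For the random Hamiltonian $H=H_V$ we have $(H-z)\theta\Psi=[H,\theta]\Psi$. Put $\psi=(H-z)^{-1}\phi_\ell$, so that $\|\psi\|\le R$. Since the resolvent is a symmetric matrix, \eqref{eq:near} gives
\[
\frac{\sqrt\ell}2\le\Big|\sum\phi_\ell\Psi\Big|=\Big|\sum\psi\,[H,\theta]\Psi\Big| .
\]
The function $[H,\theta]\Psi$ has norm at most $CMR^{-1/2}$. At the points of its support outside $\Lambda_R$ we have $|x-y|\ge R$, so these points contribute at most $CR^2e^{-\kappa R}$ to the sum. This is less than $1/4$ for small $\rho$. It follows that
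\[
\|1_{\Lambda_R}\psi\|^2\ge c\,\ell R\,M^{-2}.
\]
By Parseval's identity, we obtain on $\mathcal G$
\begin{equation}\label{eq:det}
\overline P_\ell(R)=\frac1{\pi R}\int_\RR\big\|1_{\Lambda_R}(H-E-i/R)^{-1}\phi_\ell\big\|^2dE\ge c\,\rho\ell\,e^{-C(\rho^2R+S_R)} .
\end{equation}

The event $\mathcal G$ is the intersection of at most $\ell+2D+1$ events $\{\omega_x=0\}$ and at most $11RD$ events $\{\omega_x\omega_{x'}=0\}$ with $x\neq x'$. Also, $\EE S_R\le C\rho^2R$. The union bound and Markov's inequality give
\[
\PP(\mathcal G\cap\{S_R\le1\})\ge1-C(\rho\ell+\rho^2R).
\]
With \eqref{eq:det}, this proves \eqref{eq:prob} when $\rho^2R\le1$. For $\rho^2R>1$ that statement is trivial.

For \eqref{eq:main} we use Harris' inequality \cite{Har}: two decreasing functions of independent variables are positively correlated. The events that define $\mathcal G$ are decreasing in $\omega$, and $S_R$ is increasing. Hence
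\[
\PP(\mathcal G)\ge(1-\rho)^{\ell+2D+1}(1-\rho^2)^{11RD}\ge ce^{-C\rho^2R},\qquad
\EE[S_R\mid\mathcal G]\le C\rho^2R .
\]
Taking the expectation of \eqref{eq:det} and applying Jensen's inequality conditionally on $\mathcal G$, we get \eqref{eq:main}. Since $\sup_t\EE P_1(R,t)\ge\EE\overline P_1(R)$, this implies $\xi_2\ge c\rho^{-2}$. Proposition \ref{prop:free} converts this to $\xi_2\ge c'\xi_1^2$.

Finally, multiplication by $(-1)^{x+y}$ followed by complex conjugation maps the evolution of $\phi_\ell$ with parameters $(U,V)$ to that of $\bar\phi_\ell$ with parameters $(-U,-V)$. This gives the case $U<0$. $\Box$

\begin{thebibliography}{99}
\bibitem{AW} M. Aizenman and S. Warzel, \emph{Localization bounds for multiparticle systems}, Comm. Math. Phys., 290 (2009), pp. 903--934.
\bibitem{AWbook} M. Aizenman and S. Warzel, \emph{Random Operators}, American Mathematical Society, 2015.
\bibitem{BK} V. L. Bulatov and P. E. Kornilovitch, \emph{Anomalous tunneling of bound pairs in crystal lattices}, arXiv:cond-mat/0502640, 2005.
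\bibitem{CS} V. Chulaevsky and Y. Suhov, \emph{Multi-particle Anderson localisation: induction on the number of particles}, Math. Phys. Anal. Geom., 12 (2009), pp. 117--139.
\bibitem{CT} J. M. Combes and L. Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys., 34 (1973), pp. 251--270.
\bibitem{CFKS} H. L. Cycon, R. G. Froese, W. Kirsch, and B. Simon, \emph{Schr\"odinger Operators}, Springer, 1987.
\bibitem{DT} D. Damanik and S. Tcheremchantsev, \emph{Power-law bounds on transfer matrices and quantum dynamics in one dimension}, Comm. Math. Phys., 236 (2003), pp. 513--534.
\bibitem{Dor} O. N. Dorokhov, \emph{Localization of two bound particles in a one-dimensional random potential}, Sov. Phys. JETP, 71 (1990), pp. 360--365.
\bibitem{DWP} D. H. Dunlap, H.-L. Wu, and P. W. Phillips, \emph{Absence of localization in a random-dimer model}, Phys. Rev. Lett., 65 (1990), pp. 88--91.
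\bibitem{Har} T. E. Harris, \emph{A lower bound for the critical probability in a certain percolation process}, Proc. Cambridge Philos. Soc., 56 (1960), pp. 13--20.
\bibitem{Imr} Y. Imry, \emph{Coherent propagation of two interacting particles in a random potential}, Europhys. Lett., 30 (1995), pp. 405--408.
\bibitem{JSS} S. Jitomirskaya, H. Schulz-Baldes, and G. Stolz, \emph{Delocalization in random polymer models}, Comm. Math. Phys., 233 (2003), pp. 27--48.
\bibitem{KLW} A. R. Kolovsky, J. Link, and S. Wimberger, \emph{Energetically constrained co-tunneling of cold atoms}, New J. Phys., 14 (2012), 075002.
\bibitem{KS} H. Kunz and B. Souillard, \emph{Sur le spectre des op\'erateurs aux diff\'erences finies al\'eatoires}, Comm. Math. Phys., 78 (1980), pp. 201--246.
\bibitem{OWM} F. von Oppen, T. Wettig, and J. M\"uller, \emph{Interaction-induced delocalization of two particles in a random potential: scaling properties}, Phys. Rev. Lett., 76 (1996), pp. 491--494.
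\bibitem{PS} I. V. Ponomarev and P. G. Silvestrov, \emph{Coherent propagation of interacting particles in a random potential: the mechanism of enhancement}, Phys. Rev. B, 56 (1997), pp. 3742--3759.
\bibitem{RS} R. A. R\"omer and M. Schreiber, \emph{No enhancement of the localization length for two interacting particles in a random potential}, Phys. Rev. Lett., 78 (1997), pp. 515--518.
\bibitem{SK} N. Saito and Y. Kayanuma, \emph{Resonant tunnelling of a composite particle through a single potential barrier}, J. Phys.: Condens. Matter, 6 (1994), pp. 3759--3766.
\bibitem{She} D. L. Shepelyansky, \emph{Coherent propagation of two interacting particles in a random potential}, Phys. Rev. Lett., 73 (1994), pp. 2607--2610.
\bibitem{SVW} C. Shubin, R. Vakilian, and T. Wolff, \emph{Some harmonic analysis questions suggested by Anderson--Bernoulli models}, Geom. Funct. Anal., 8 (1998), pp. 932--964.
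\bibitem{TAEF} D. Thongjaomayum, A. Andreanov, T. Engl, and S. Flach, \emph{Taming two interacting particles with disorder}, arXiv:1908.06643, 2019.
\bibitem{ZBK} J. M. Zhang, D. Braak, and M. Kollar, \emph{Bound states in the one-dimensional two-particle Hubbard model with an impurity}, Phys. Rev. A, 87 (2013), 023613.
\end{thebibliography}

\end{document}
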